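# Poisson traces on Coulomb branches and intersection cohomology of quiver varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Proudfoot conjectured that the zeroth Poisson homology of a symplectic cone is the intersection cohomology of its symplectic dual. We prove this for the Coulomb branch of every good quiver gauge theory, allowing loops and multiple arrows. We also prove the deformed and quantized versions. The bridge between the two branches is the Fourier duality between orthogonal linear intersections studied by Mirković and Riche.

## 1. Results

Let $Q$ be a finite quiver with vertex set $I$. We encode a framing $w$ by a loop-free vertex $\infty\in I$ and $w_i$ arrows $\infty\to i$. Write
$$\langle d,e\rangle=\sum_i d_ie_i-\sum_{i\to j}d_ie_j,\qquad (d,e)=\langle d,e\rangle+\langle e,d\rangle .$$
Let $N_d$ be the space of representations of dimension $d$, and put $G_d=\prod_{i\ne\infty}GL(d_i)$.

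Fix $v$ with $v_\infty=1$ and $G_v\neq1$. The theory $(G_v,N_v)$ is **good** if
$$(d,v-d)\le-2\quad\text{for all }0<d<v. \tag{1}$$
Equivalently, the preprojective algebra has a simple module of dimension $v$ [CB].

The Higgs branch $M_H=\mu^{-1}(0)/\!/G_v$ then has dimension $2D$, where $D=1-\langle v,v\rangle$. Let $M\to M_H$ be Nakajima's resolution, with stability "generated by the framing".

Put $k=\mathbb C[\hbar,m_e]$, with one mass $m_e$ for each arrow, and $\mathfrak m=(\hbar,m_e)$. Let $A$ be the quantized Coulomb branch algebra over $k$ [BFN], so that $A/\mathfrak mA=\mathbb C[M_C]$. Define
$$\operatorname{Tr}(A)=A/\hbar^{-1}[A,A].$$
Its reduction modulo $\mathfrak m$ is $HP_0(M_C)=\mathbb C[M_C]/\{\mathbb C[M_C],\mathbb C[M_C]\}$. We halve cohomological degrees, so that $\deg\hbar=\deg m_e=1$.

Finally, put $\mathsf a=\sum_{d\ne0}\mathsf a_d(q^{-1})z^d$, where $\mathsf a_d$ is the Kac polynomial of $Q$. We write $\operatorname{Exp}$ for the plethystic exponential in $q$ and $z$.

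**Theorem.** For every good quiver gauge theory, $\operatorname{Tr}(A)$ is a free graded $k$-module, and
$$\sum_j\dim HP_0(M_C)_j\,q^j=\sum_j\dim IH^{2j}(M_H)\,q^j=-q^D\,[z^v]\operatorname{Exp}(-\mathsf a).$$

Thus $HP_0(M_C)\cong IH^*(M_H)$ as graded vector spaces. Likewise $\operatorname{Tr}(A)$ is isomorphic, as a graded $k$-module, to the intersection cohomology of $M_H$ equivariant for the flavour and scaling tori.

**Corollary.** Put $N=\dim IH^*(M_H)$, and fix any values of the masses.

1. The quantization at $\hbar=1$ has $\dim HH_0=N$. In particular it has at most $N$ finite-dimensional simple modules.
2. The deformed Coulomb branch has $\dim HP_0=N$. If it is smooth, its middle Betti number equals $\dim HP_0(M_C)$.

Some hypothesis such as (1) is necessary. For $GL(1)$ with one flavour, $M_C=\mathbb C^2$ has no Poisson traces, while $M_H$ is a point.

### Previous results

The conjecture is [Pr, Conjecture 3.4]. Nakajima states its gauge-theoretic and quantized forms in [Na, §4]. Proudfoot proved the hypertoric case, which covers abelian theories. The nonabelian families I know to have been computed are Slodowy slices in the full nilpotent cone [ES1] and symmetric powers of Kleinian singularities [ES2].

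Even for type A S3-varieties, the Kostka polynomial formula of Proudfoot and Schedler [PS] is conditional on this conjecture. The theorem covers these varieties. It also covers all affine Grassmannian slices $\overline{\mathcal W}{}^\lambda_\mu$ of type ADE with $\mu$ dominant [BFN2], and all good affine and wild theories. Part 2 of the corollary is the constancy of $HP_0$ predicted by Etingof and Schedler [ES3], here along the mass deformation and without assuming that $M_C$ has a symplectic resolution.

The recent work on the Hikita conjecture [OAI] concerns a different quotient of the Coulomb algebra. The refined quantum Hikita conjecture, proved for ADE quivers with minuscule framings and for the Jordan quiver in [DKK], concerns twisted traces near Kähler parameter $z=0$. Our theorem concerns the singular value $z=1$, and uses neither result. We do not treat the opposite comparison, between $HP_0(M_H)$ and $IH^*(M_C)$.

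### Method and credit

We take two ideas from [MR]. First, Fourier transform identifies the Borel–Moore homology of an intersection of subbundles with that of the orthogonal intersection. We apply this to the zero fibre of the moment map and the stabilizer space $\{(\xi,s):\xi\cdot s=0\}$. Second, convolution can be computed after pushing into an ambient bundle, because a scaling action makes its Euler class a non-zero-divisor.

The nilpotent stabilizer spaces give a Hall algebra that maps to $A$. Its shuffle description and this map also appear in Jindal–Neguț [JN2], and the degree conditions in §4 are of the kind used in [JN1]. We prove the versions we need. The main new steps are the acyclicity theorem in §4 and the comparison of traces in §§5–7.

## 2. Fourier duality and the Higgs branch

In this section we use the full group $GL_d=\prod_{i\in I}GL(d_i)$. Put
$$\Sigma_d=\{(\xi,s)\in\mathfrak{gl}_d\times N_d:\xi\cdot s=0\},$$
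and let $\Sigma_d^{\rm nil}$ be the locus where $\xi$ is nilpotent. Over a field with $q^{-1}$ elements, one has [Hua, Mo]
$$\sum_d\frac{|\Sigma_d|}{|GL_d|}z^d=\operatorname{Exp}\frac{\mathsf a}{1-q},\qquad
\sum_d\frac{|\Sigma^{\rm nil}_d|}{|GL_d|}z^d=\operatorname{Exp}\frac{q\,\mathsf a}{1-q}. \tag{2}$$

We use the following theorem of Davison, Hennecart and Schlegel Mejia [DHS]. There is an isomorphism of graded mixed Hodge structures
$$\bigoplus_d H^{BM}_{-\bullet-2\langle d,d\rangle}\bigl(\mu_d^{-1}(0)/GL_d\bigr)\cong\operatorname{Sym}\bigl(\mathfrak b\otimes H^\bullet(B\mathbb C^*)\bigr). \tag{3}$$
Here $\mathfrak b$ is the positive part of a Borcherds algebra for the form $(\ ,\ )$. Its real simple roots are the loop-free vertices. Its generators are shifted intersection cohomology groups of cones, hence pure. For good $v$, the generators of weight $v$ are $IH^{\bullet+2D}(M_H)$.

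**Proposition 1.** For good $v$, $\ \sum_j\dim IH^{2j}(M_H)q^j=-q^D[z^v]\operatorname{Exp}(-\mathsf a)$.

*Proof.* Over $N_d$, consider the trivial bundle with fibre $\mathfrak{gl}_d\oplus N_d$. Let $F_1$ be the graph of $\xi\mapsto\xi\cdot s$, and let $F_2=\mathfrak{gl}_d\oplus0$. Then
$$F_1\cap F_2=\Sigma_d,\qquad F_1^\perp\cap F_2^\perp=\mu_d^{-1}(0).$$
As in [MR, §§1.2–1.4], the homology of such an intersection is the Ext group between the two constant sheaves. Fourier transform takes $\mathbb C_F$ to $\mathbb C_{F^\perp}[-2\operatorname{rk}F]$. Hence the left side of (3) is $\bigoplus_dH^{BM}_{-\bullet}(\Sigma_d/GL_d)$. By purity and (2), $\mathfrak b$ is even with character $\mathsf a$, as in [Da].

Borcherds' denominator identity [Bo] now gives
$$\operatorname{Exp}(-\mathsf a)=\sum_w\sum_\Gamma(-1)^{\ell(w)+|\Gamma|}q^{\deg\Gamma}z^{\rho-w(\rho-\gamma)}.$$
Here $w$ runs over the Weyl group, $\Gamma$ runs over finite sets of pairwise orthogonal imaginary generators, and $\gamma$ is the total weight of $\Gamma$.

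Suppose the exponent of $z$ equals $v$. If $w\ne1$, strict dominance of $\rho-\gamma$ gives a real simple root $\alpha_i$ with $(v,\alpha_i)>0$. This contradicts (1). So $w=1$, and (1) forces $|\Gamma|=1$. ∎

## 3. The Hall algebra

From now on all dimension vectors have $d_\infty\le1$. Call $d$ *framed* if $d_\infty=1$, and *unframed* otherwise.

Let $[d]$ be a set with $d_i$ elements of colour $i$. Take variables $x_\nu$ for $\nu\in[d]$, with $x_\infty=0$. Let $W$ be the Weyl group of $G_d$, and put $R_d=k[x]^W$. The letter $\alpha$ runs over all roots of $G_d$, and $\varphi$ runs over the weights of $N_d$ with multiplicity. If $\varphi$ comes from the arrow $e$, write $\hat\varphi=\varphi+m_e$. The indicator vector of $S\subset[d]$ is $1_S$.

For $[d]=S\sqcup S'$ put
$$K(S,S')=\frac{\prod_{\varphi(1_S)=1}(\hat\varphi+\hbar/2)\prod_{\varphi(1_S)=-1}(\hat\varphi-\hbar/2)}{\prod_{\alpha(1_S)=1}(-\alpha)(\alpha+\hbar)}.$$
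Define an associative product on symmetric rational functions by
$$f*g=\sum_{S\sqcup S'}f(x_S)\,g(x_{S'})\,K(S,S').$$
Let $Y_d$ be the $R_d$-module spanned by the products $f_1*\dots*f_l$ with $f_j\in R_{d^j}$ and $\sum d^j=d$.

In characters, an element of degree $j$ and dimension vector $d$ counts as $q^{j+\langle d,d\rangle}z^d$. This convention is multiplicative for $*$. Let $\mathsf a^0$ and $\mathsf a^1$ be the unframed and framed parts of $\mathsf a$.

**Proposition 2.**

(a) Each $Y_d$ is free over $k$. The unframed and framed parts of $Y/\mathfrak mY$ have characters
$$\operatorname{Exp}\frac{q\,\mathsf a^0}{1-q}\qquad\text{and}\qquad q\,\mathsf a^1\operatorname{Exp}\frac{q\,\mathsf a^0}{1-q}.$$

(b) Let $k'$ be $k/(\hbar)$, or its quotient $\mathbb C[t]$ in which every $m_e$ equals $t$. Specialization embeds $Y_d\otimes k'$ in $(\prod_\alpha\alpha)^{-1}k'[x]$.

*Proof.* Let a torus $\mathbb T$ scale $\xi$ with weight $\hbar$ and the arrow $e$ with weight $m_e-\hbar/2$. Put $H=H^{BM}_{G_d\times\mathbb T}(\Sigma_d^{\rm nil})$.

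Stratify by the Jordan type of $\xi$. Each stratum is a vector bundle over an orbit. Its homology is free of rank one over the polynomial $k$-algebra generated by the Chern classes of the multiplicity spaces of the Jordan blocks. These groups are even, so they are the quotients of a filtration of $H$. Hence $H$ is $k$-free and its character is computed by (2). In the framed case, omitting the group $GL(1)$ at $\infty$ multiplies the character by $1-q$.

The nilpotent cone $\mathcal N$ is a contractible rational homology manifold. So pushforward gives a map
$$j:H\to H^{BM}_{G_d\times\mathbb T}(\mathcal N\times N_d)=R_d,\qquad j[0\times N_d]=\epsilon:=|W|^{-1}\prod_\alpha(\alpha+\hbar).$$
We have $s\ne0$ on the complement of $\Sigma_d^{\rm nil}$, so the Euler class of $N_d$ kills $\ker j$. This class is nonzero in the polynomial ring of each stratum, because of the masses. Therefore $j$ is injective. The same argument applies to the subtori corresponding to $k'$.

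For a flag of graded subspaces of type $(d^1,\dots,d^l)$, let $P$ be its stabilizer and $\mathfrak u$ the nilradical. Let $N_{\ge0}$ and $N_{>0}$ be the representations that preserve the flag and strictly lower it, respectively. Then $\xi\cdot s$ is a section of $N_{>0}$ over $G_d\times_P(\mathfrak u\times N_{\ge0})$. Cap its localized Euler class with $f_1\otimes\dots\otimes f_l$ and push forward to $H$. By localization on $G_d/P$, the image of this class under $j$ is $\epsilon\cdot(f_1*\dots*f_l)$.

These classes span $H$. For a given orbit, use the flag $(\ker\xi^i)_i$. The map $G_d\times_P\mathfrak u\to\mathcal N$ has image the orbit closure and is an isomorphism over the orbit. Every $s$ commuting with $\xi$ preserves the flag. The map $\xi:N_{\ge0}\to N_{>0}$ is onto, by the Richardson identity $[\mathfrak p,\xi]=\mathfrak u$ applied to the direct sum of two vertex spaces. So the localized Euler class restricts to the fundamental class of the stratum. The Chern classes of the spaces $\ker\xi^i/\ker\xi^{i-1}$ generate its polynomial ring, by descending induction on $i$.

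Thus $\epsilon^{-1}j$ identifies $H$ with $Y_d$, compatibly with specialization. Both claims follow. ∎

For unframed $a$, put $(\tau a)(x)=a(x-\hbar(1,\dots,1))$. Make the framed part of $Y$ a bimodule over the unframed part by $a*f$ and $f\cdot a:=f*\tau a$.

For $\infty\notin S$ we have $K(S',S)(x)=K(S,S')(x-\hbar1_S)$. By Proposition 2(b), the following elements therefore lie in $Y$:
$$\{a,f\}=\hbar^{-1}(a*f-f\cdot a),\qquad [a,b]_\hbar=\hbar^{-1}(a*b-b*a).$$
Put $\partial_S=\sum_{\nu\in S}\partial/\partial x_\nu$. At $\hbar=0$ these elements become
$$\{a,f\}=\sum_S\partial_S\bigl(a(x_S)f(x_{S'})K\bigr),\qquad [a,b]_0=\sum_Sa(x_S)b(x_{S'})\,\partial_SK. \tag{4}$$

Let $\mathcal T$ be the quotient of $Y_v$ by the span of all $\{a,f\}$. We first compute $\mathcal T$, and then show that it equals $\operatorname{Tr}(A)$.

## 4. The divergence complex

Until Proposition 6 we work over $\mathbb C[t]$, with $\hbar=0$ and every $m_e=t$. Write $\bar Y=Y\otimes\mathbb C[t]$. Its product is commutative. For a partition $\mathbf S$ of $[d]$, the kernel is $K_{\mathbf S}=\prod\hat\varphi/\prod\alpha$, where both products run over pairs of indices in different blocks.

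For framed $f$ and unframed $a_1,\dots,a_j$ in $\bar Y$, define the $j$-vector field
$$f\,\mathsf da_1\cdots\mathsf da_j=\sum_{\mathbf S=(S_0,\dots,S_j)}f(x_{S_0})\prod_ia_i(x_{S_i})\;K_{\mathbf S}\;\partial_{S_1}\wedge\dots\wedge\partial_{S_j}.$$
Let $C_j$ be the span of these fields with total dimension vector $v$. Since $\partial_{S\sqcup S'}=\partial_S+\partial_{S'}$, the symbol $\mathsf d$ obeys the Leibniz rule.

By (4), the usual divergence satisfies
$$\operatorname{div}(f\,\mathsf da)=\{a,f\},\qquad
\operatorname{div}(f\,\mathsf da\,\mathsf db)=\{a,f\}\,\mathsf db-\{b,f\}\,\mathsf da+f\,\mathsf d[a,b]_0. \tag{5}$$
For larger $j$, the product rule gives one term $\{a_i,f\}$ for each index and one term $\mathsf d[a_i,a_l]_0$ for each pair. So $(C_\bullet,\operatorname{div})$ is a graded complex, with $\deg\partial_S=-1$, and $H_0(C)=\mathcal T\otimes\mathbb C[t]$.

### Symbols at infinity

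Let $\Pi$ be a partition of $[d]$. Its *moving blocks* $B_1,\dots,B_{|\Pi|}$ are the blocks not containing $\infty$. In the framed case there is one more block $B_0$. Put $\mathfrak t_\Pi=\{u=\sum_{i\ge1}u_i1_{B_i}\}$ and $u_0=0$. Define
$$L_\Pi(u)=\frac{\prod\varphi(u)}{\prod\alpha(u)},$$
with both products over the forms that are nonzero on $\mathfrak t_\Pi$. If $d^i$ is the dimension vector of $B_i$, the degree of $L_\Pi$ is
$$\delta_\Pi=-\sum_{i<l}(d^i,d^l)=-\tfrac12\sum_i(d^i,d-d^i). \tag{6}$$

Consider a function $f$, not necessarily symmetric, whose *numerator* $\tilde f=f\prod_\alpha\alpha$ is a polynomial. Say that $f$ has **order $\le p$** if
$$\deg_uf(y+u)\le p+\delta_\Pi-|\Pi|\qquad\text{for all }\Pi,\text{ with }u\in\mathfrak t_\Pi.$$
Its **symbols** at order $p$ are
$$\sigma_\Pi f=\lim_{\varepsilon\to0}\varepsilon^{p-|\Pi|}\,\frac{f(y+u/\varepsilon)}{L_\Pi(u/\varepsilon)}.$$
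They are homogeneous of degree $p-|\Pi|$ in $u$, with poles in $u$ only along $u_i=u_l$. The **depth** of $f$ is the largest $|\Pi|$ with $\sigma_\Pi f\neq0$.

For unframed $d\ne0$, let $\mathfrak n_d\subset\bar Y_d$ consist of the elements of order $\le1$. For framed $d$, let $\mathcal H_d\subset\bar Y_d$ consist of the elements of order $\le0$. The one-block partition shows that these are the smallest possible orders, and that elements of $\mathfrak n_d$ are translation invariant. We need three properties.

**(S1) Products.** Let $F=K_{\mathbf S}\prod f_i(x_{S_i})$, where $f_i$ has order $\le p_i$ and depth $\kappa_i$. Let $k^*$ be the number of moving blocks of the common refinement of $\Pi$ and $\mathbf S$. Then
$$\deg_uF(y+u)\le\sum p_i+\delta_\Pi-k^*, \tag{7}$$
with strict inequality if $k^*>\sum\kappa_i$.

To see this, add the degree bounds for the numerators $\tilde f_i$ on the partitions induced by $\Pi$. Setting a translation parameter to zero cannot raise the degree of a polynomial.

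Consequently $F$ has order $\le\sum p_i$. Its symbol $\sigma_\Pi F$ is the product of the symbols of the $f_i$ if $\Pi$ refines $\mathbf S$, and is zero otherwise.

**(S2) Refinement.** Let $\Pi'$ refine $\Pi$, and put $e=|\Pi'|-|\Pi|$. Let $L_{\Pi'/\Pi}$ consist of the factors of $L_{\Pi'}$ that vanish on $\mathfrak t_\Pi$. For generic $u\in\mathfrak t_\Pi$ and $u'\in\mathfrak t_{\Pi'}$, the following limits exist and agree:
$$\lim_{\varepsilon\to0}\varepsilon^e(\sigma_{\Pi'}f)(u+\varepsilon u';y)=\lim_{\varepsilon\to0}\varepsilon^{-e}\frac{(\sigma_\Pi f)(u;y+u'/\varepsilon)}{L_{\Pi'/\Pi}(u'/\varepsilon)}.$$
Indeed, the order conditions bound the $u$-degree of $\tilde f(y+u+u')$ by some $b$, and its total degree in $(u,u')$ by some $b'$. Both limits extract the component of bidegree $(b,b'-b)$, with the same denominator.

Taking $e=1$, we see that symbols have at most simple poles in $u$, with residues determined by coarser symbols. Hence *a nonzero symbol with $|\Pi|$ minimal is polynomial in $u$*.

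**(S3) Coefficients.** For $f\in\bar Y_d$,
$$\sigma_\Pi f\in U_\Pi:=\mathbb C(u)\otimes_{\mathbb C}\bigl(\mathfrak n_{d^1}\otimes\dots\otimes\mathfrak n_{d^{|\Pi|}}\otimes\mathcal H_{d^0}\bigr).$$
The last factor is omitted in the unframed case.

To prove this, expand the numerator of a shuffle product at $y+u$. Group its terms by the dimension vectors of the sets $S_j\cap B_i$. The factors joining different $B_i$ are polynomials symmetric in each such set. So every coefficient in $u$ is the numerator of an element of $\bigotimes_i\bar Y_{d^i}$. Now apply (S2), refining one block at a time.

### A monomial basis

The depth filtrations on $\mathfrak n_d$ and $\mathcal H_d$ have torsion-free quotients over $\mathbb C[t]$. Choose homogeneous bases adapted to them. For a basis element $\beta\in\mathfrak n_d$ and $e\ge0$, put $\beta_e=\bar x^{\,e}\beta$, where $\bar x$ is the mean of its variables. This has order $\le e+1$ and the same depth as $\beta$.

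A **monomial** is a basis element $h$ of $\mathcal H$ times a supercommutative monomial in the even elements $\beta_e$ and the odd elements $\mathsf d\beta_e$. In the unframed case $h$ is omitted. A monomial has three invariants:

- Its *length* is the number of factors other than $h$.
- Its *depth* is the sum of the depths of its factors, where $\mathsf d\beta_e$ has the depth of $\beta$.
- Its *order* is the sum of $e+1$ for each $\beta_e$ and $e$ for each $\mathsf d\beta_e$.

Say that a $j$-vector field has order $\le p$ if its coefficients have order $\le p+j$, and take symbols coefficientwise. By (S1) and (S3), a monomial of order $p$ has order $\le p$ in this sense, and its symbols lie in $\Lambda^j\mathfrak t_\Pi\otimes U_\Pi$.

**Lemma 3.** Let $\eta$ be a nontrivial linear combination of monomials of order $p$, and let $\kappa$ be their largest depth. Then $\sigma_\Pi\eta=0$ for $|\Pi|>\kappa$, and $\sigma_\Pi\eta\neq0$ for some $\Pi$ with $|\Pi|=\kappa$.

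*Proof.* The vanishing follows from (S1). For the second claim we may therefore discard the monomials of depth less than $\kappa$.

Choose a remaining monomial of minimal length, and let $\Pi_0$ have blocks with the dimension vectors of its factors. Longer monomials have zero $\Pi_0$-symbol. For the shortest monomials with these dimension vectors, $\sigma_{\Pi_0}$ replaces $\beta_e$ by $u_i^e\beta$ and $\mathsf d\beta_e$ by $u_i^e\beta\,\partial_{u_i}$, and supersymmetrizes. Hence $\sigma_{\Pi_0}\eta\ne0$.

This symbol is a combination of basis tensors $\beta^1\otimes\dots\otimes\beta^l\otimes h$ of total depth $\kappa$. Fix a list of depths that occurs. Consider the refinements of $\Pi_0$ having these numbers of moving blocks inside the respective blocks. Tensors with any other list of depths contribute zero. Tensors with the chosen list have linearly independent families of symbols, because the bases are adapted. By (S2), $\sigma_\Pi\eta\ne0$ for one such refinement. ∎

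**Lemma 4.** Let $\eta$ be a $W$-invariant $j$-vector field of order $\le p$, with $\sigma_\Pi\eta\in\Lambda^j\mathfrak t_\Pi\otimes U_\Pi$ for all $\Pi$. Then some combination of monomials of order $p$ has the same symbols as $\eta$.

*Proof.* Let $l$ be the smallest $|\Pi|$ with $\sigma_\Pi\eta\ne0$. By (S2), the symbols with $|\Pi|=l$ are polynomial in $u$, of degree $p+j-l$. In each of them replace $y$ by $x$, replace $u_i$ by the mean of the variables in $B_i$, and replace $\partial_{u_i}$ by $\partial_{B_i}$. Multiply by $K_\Pi$ and sum over these $\Pi$.

By $W$-invariance, the result is a combination of monomials of order $p$ and length $l$. By (S1), it has the same symbols as $\eta$ whenever $|\Pi|\le l$. Subtract it and repeat. ∎

Lemma 4 with $j=0$, together with induction on $p$, shows that monomials span $\bar Y$. By the Leibniz rule they also span $C$. Lemma 3 shows that they are bases. Comparison with Proposition 2(a) gives
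$$\operatorname{ch}(\mathfrak n/t)=q\,\mathsf a^0,\qquad\operatorname{ch}(\mathcal H/t)=q\,\mathsf a^1. \tag{8}$$

### Acyclicity

**Proposition 5.** If $v$ is good, then $H_j(C)=0$ for $j>0$, and $H_0(C)$ is free over $\mathbb C[t]$.

*Proof.* Filter $C$ by the pairs $(p,\kappa)=(\text{order},\text{depth})$ of monomials, ordered lexicographically. By Lemma 3, the step $F_{p,\kappa}$ consists exactly of the elements of order $\le p$ whose symbols vanish for $|\Pi|>\kappa$. Moreover, the map
$$\eta\longmapsto(X_\Pi)_{|\Pi|=\kappa},\qquad X_\Pi=L_\Pi\,\sigma_\Pi\eta,$$
is injective on $\operatorname{gr}_{p,\kappa}C$. Here $X_\Pi$ is a $j$-vector field on $\mathfrak t_\Pi$ whose coefficients are homogeneous in $u$ of degree $p+j+\delta_\Pi-\kappa$.

*The divergence preserves the filtration and acts on each $X_\Pi$ as the divergence in $u$.* Consider a term $F\,\partial_{S_1}\wedge\dots\wedge\partial_{S_j}$ of a monomial of type $(p,\kappa)$. Let $\mathbf S$ be the partition given by all its factors. We compare $\deg_u\partial_{S_i}F$ with the required bound $p+j-1+\delta_\Pi-|\Pi|$.

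- If $\Pi$ refines $\mathbf S$, then $\partial_{S_i}$ acts as a derivative in $u$. The bound holds, and it is strict for $|\Pi|>\kappa$.
- Otherwise $k^*\ge|\Pi|+1$. Differentiating in $y$ does not raise the $u$-degree, so (7) gives the bound. It is strict for $|\Pi|\ge\kappa$.

For $|\Pi|=\kappa$ only terms of the first kind survive. This proves the claim.

*The image of $\operatorname{gr}_{p,\kappa}C$ is stable under wedging with $\mathcal E=\sum u_i\partial_{u_i}$.* If $\eta\in F_{p,\kappa}$, the field $(\sum x_\nu\partial_{x_\nu})\wedge\eta$ has order $\le p$ and symbols $\mathcal E\wedge\sigma_\Pi\eta$. It need not belong to $C$, but Lemma 4 supplies an element of $C$ with the same symbols.

Euler's identity on the $\kappa$-dimensional space $\mathfrak t_\Pi$ gives
$$\operatorname{div}(\mathcal E\wedge X_\Pi)+\mathcal E\wedge\operatorname{div}X_\Pi=(p+\delta_\Pi)X_\Pi .$$
We have $p\ge0$. If $\kappa\ge1$, then $\delta_\Pi>0$ by (1) and (6). So this null-homotopic endomorphism of $\operatorname{gr}_{p,\kappa}C$ is diagonalizable with positive integer eigenvalues. It is therefore invertible, and $\operatorname{gr}_{p,\kappa}C$ is acyclic.

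The only monomials of depth zero are the basis elements of $\mathcal H_v$ of depth zero. Their span lies in $C_0$, and its inclusion in $C$ is a quasi-isomorphism. ∎

**Proposition 6.** If $v$ is good, then $\mathcal T$ is free over $k$, and $\mathcal T/\mathfrak m\mathcal T$ has Hilbert series $-q^D[z^v]\operatorname{Exp}(-\mathsf a)$.

*Proof.* By Proposition 5, $C/tC$ resolves $\mathcal T/\mathfrak m\mathcal T$. By the monomial basis and (8), its Euler characteristic is
$$q^{-\langle v,v\rangle}[z^v]\;q\,\mathsf a^1\operatorname{Exp}\Bigl(\frac{q\,\mathsf a^0}{1-q}-\frac{\mathsf a^0}{1-q}\Bigr)=-q^D[z^v]\operatorname{Exp}(-\mathsf a).$$

The module $\mathcal T$ is the cokernel of the map $a\otimes f\mapsto\{a,f\}$ between free graded $k$-modules. For freeness it suffices to lift every element of the kernel modulo $\mathfrak m$ to the kernel over $k$, since this gives $\operatorname{Tor}_1^k(\mathcal T,\mathbb C)=0$. The bimodule axioms show that the following elements lie in the kernel over $k$:
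$$(a*b)\otimes f-a\otimes(b*f)-b\otimes(f\cdot a),$$
$$b\otimes\{a,f\}-a\otimes\{b,f\}+[a,b]_\hbar\otimes f.$$
Modulo $\mathfrak m$, the first family gives the Leibniz relations. The quotient by these is $C_1/tC_1$, by the monomial basis. By (5), the second family spans the image of $C_2/tC_2$. Since $H_1(C/tC)=0$, the two families span the kernel modulo $\mathfrak m$. ∎

## 5. The map to the Coulomb branch

Let $\Lambda$ be the cocharacter lattice of $G_v$, and put $R=R_v$. Abelianization embeds $A$ in the $W$-invariant difference operators $a=\sum_{\lambda\in\Lambda}a_\lambda(x)r^\lambda$, where $r^\lambda f(x)=f(x+\hbar\lambda)r^\lambda$. The sums of the coordinates of $\lambda$ in each colour define the charge grading $A=\bigoplus A_d$. Put
$$e_\lambda=\prod_{\varphi(\lambda)<0}\ \prod_{j=0}^{-\varphi(\lambda)-1}\bigl(\hat\varphi-(j+\tfrac12)\hbar\bigr),\qquad
c_\lambda=e_\lambda\Big/\prod_{\alpha(\lambda)>0}\ \prod_{j=0}^{\alpha(\lambda)-1}(\alpha+j\hbar).$$
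We use two standard facts; see [BFN, §§4–6], [BFN2, Appendix A] and [Kl].

**(C1)** The algebra $A$ has a multiplicative filtration $A_{\le\lambda}$ indexed by dominant coweights. Elements of $A_{\le\lambda}$ involve only shifts conjugate to dominant coweights $\le\lambda$. Taking the coefficient of $r^\lambda$ identifies $A_{\le\lambda}/A_{<\lambda}$ with $k[x]^{W_\lambda}c_\lambda$. In particular, $A$ contains $R$ and the monopole operators $\sum_{w\in W/W_\lambda}w(fc_\lambda r^\lambda)$ for minuscule $\lambda$.

**(C2)** At $\hbar=1$, each coefficient $a_\lambda$ is a polynomial multiple of $e_\lambda$ divided by a product of distinct forms $\alpha+j$, with $\alpha>0$ and $j\in\mathbb Z$.

**Lemma 7.** For $d\le v$ there are homogeneous $k$-linear maps $\Phi:Y_d\to A_d$ for unframed $d$, and $\iota:Y_d\to A_{d-v}$ for framed $d$, such that
$$\iota(a*f)=\Phi(a)\iota(f),\qquad\iota(f\cdot a)=\iota(f)\Phi(a),\qquad\iota|_R=\mathrm{id}.$$

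*Proof.* Temporarily treat $x_\infty$ as a variable with its own shift operator. For $f\in Y_d$, the function $f^\sharp=f\prod_\alpha(\alpha+\hbar)$ is a polynomial. In this normalization the shuffle kernel is
$$K^\sharp(S,S')=\prod_{\varphi(1_S)=\pm1}(\hat\varphi\pm\hbar/2)\prod_{\alpha(1_S)=1}\frac{\alpha-\hbar}{\alpha}.$$

For $\lambda\in\mathbb N^{[v]}$, let $y_\lambda$ be the coloured set $\{x_\nu+j\hbar:0\le j<\lambda_\nu\}$. Define rational functions $\gamma_\lambda$ by $\gamma_0=1$ and
$$\gamma_{\lambda+1_\nu}=\gamma_\lambda\;c_{1_\nu}(x+\hbar\lambda)\big/K^\sharp(y_\lambda,\,x_\nu+\hbar\lambda_\nu).$$
This is consistent. For $\nu\neq\nu'$, the factors of $c_{1_\nu}(x)c_{1_{\nu'}}(x+\hbar1_\nu)$ that involve both indices form $K(\nu,\nu')$, and $K(\nu,\nu')/K^\sharp(\nu,\nu')$ is symmetric in $\nu,\nu'$. Induction gives
$$\gamma_\lambda(x)\gamma_{\lambda'}(x+\hbar\lambda)=\gamma_{\lambda+\lambda'}(x)\,K^\sharp(y_\lambda,\;y_{\lambda+\lambda'}\setminus y_\lambda). \tag{9}$$

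Set $\Phi(f)=\sum_\lambda f^\sharp(y_\lambda)\gamma_\lambda r^\lambda$, summed over $\lambda$ of charge $d$. When a shuffle product is evaluated at $y_\lambda$, the factors $\alpha-\hbar$ kill every splitting except those where $S$ is an initial segment of each string. So (9) shows that $\Phi$ is multiplicative. For $f\in R_d$, only the vectors $\lambda=1_S$ contribute, and
$$\Phi(f)=\sum_Sf(x_S)\,c_{1_S}r^{1_S}.$$

Let $\varpi=r^{(1,\dots,1)}$. The $\gamma_\lambda$ are translation invariant, so $\varpi^{-1}\Phi(a)\varpi=\Phi(\tau a)$. For framed $f$, put $\iota(f)=\Phi(f)\varpi^{-1}$. The three identities follow. The operators $\Phi(a)$ and $\iota(f)$ do not shift $x_\infty$, so we may set $x_\infty=0$. They are then sums of products of monopole operators for coweights $\pm1_S$, and hence lie in $A$. ∎

**Lemma 8.**

(a) The map $R\to\operatorname{Tr}(A)$ is onto.

(b) Let $O$ be a commutative $\operatorname{Frac}(k)$-algebra with chosen units $z_i$, $i\neq\infty$. Then $A_0\otimes O$ is spanned over $O$ by $R$ and the elements $ba-z^dab$, where $a\in A_d$ and $b\in A_{-d}$.

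*Proof.* Commutators with the linear elements of $R$ kill $A_d$ in $\operatorname{Tr}(A)$ for $d\ne0$. So in both parts it suffices to realize every leading coefficient at a dominant $\lambda\ne0$ of charge zero, and then use induction on $\lambda$.

Write $\lambda=\lambda^++\lambda^-$ for the decomposition into coordinatewise positive and negative parts. No root or weight takes opposite signs on $\lambda^+$ and $\lambda^-$. Hence $c_{\lambda^\pm}(x)\,c_{\lambda^\mp}(x+\hbar\lambda^\pm)=c_\lambda(x)$.

Let $P^\pm$ be the $W_\lambda$-invariant polynomials in the variables with $\pm\lambda_\nu>0$. Put $P=P^+\otimes P^-\otimes k[p_{i,e}]$, where the $p_{i,e}$, $e\geq 1$, are formal variables. Sending $p_{i,e}$ to the $e$-th power sum in colour $i$ gives a surjection $\pi:P\to k[x]^{W_\lambda}$. Let $\Theta$ be the $(P^+\otimes P^-)$-algebra automorphism
$$\Theta(p_{i,e})=p_{i,e}+\sum_{\nu\text{ of colour }i,\ \lambda_\nu>0}\bigl((x_\nu+\hbar\lambda_\nu)^e-x_\nu^e\bigr).$$

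Given $f^\pm\in P^\pm$ and $g\in k[p_{i,e}]$, use (C1) to choose $a$ and $b$ with leading coefficients $f^+c_{\lambda^+}$ and $f^-\pi(g)c_{\lambda^-}$. Then $ab$ and $ba$ have leading coefficients $\pi\Theta(f^+f^-g)\,c_\lambda$ and $\pi(f^+f^-g)\,c_\lambda$.

(a) Modulo $\hbar$, the operator $(\Theta-1)/\hbar$ is a locally nilpotent derivation. It takes $\sum_ip_{i,1}$ to a nonzero constant, so it is onto. By graded Nakayama, $(\Theta-1)/\hbar$ is onto.

(b) Let $J=\ker\pi$, and let $d$ be the charge of $\lambda^+$. Over $O$, the submodule $J+(1-z^d\Theta)P$ contains $\Theta^jJ$ for every $j\in\mathbb Z$. So it suffices to show that $\sum_j\Theta^jJ$ is the unit ideal over $\operatorname{Frac}(k)$.

Otherwise some geometric point of $\operatorname{Spec}P$ has its whole $\Theta$-orbit in $V(J)$. Power sums determine divisors on the line in characteristic zero. So for each colour $i$ we obtain a divisor $Z_i$ such that
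$$Z_i+j\sum_{\nu\text{ of colour }i,\ \lambda_\nu>0}\bigl([x_\nu+\hbar\lambda_\nu]-[x_\nu]\bigr)$$
is effective for all $j\in\mathbb Z$. For some colour the sum is a nonzero divisor, since its first moment is nonzero. This is a contradiction. ∎

By Lemmas 7 and 8(a), $\iota$ induces a graded surjection
$$\mathcal T\twoheadrightarrow\operatorname{Tr}(A). \tag{10}$$

## 6. Generically twisted traces

Let $\mathbb L=\operatorname{Frac}(k)(z_i:i\ne\infty)$. Define
$$\mathcal G(Y)=\frac{Y_v\otimes\mathbb L}{\langle f\cdot a-z^d\,a*f\rangle},\qquad
\mathcal G(A)=\frac{A_0\otimes\mathbb L}{\langle ba-z^dab\rangle},$$
where $d$ is the dimension vector or charge of $a$. Put $n=\dim H^*(M)$. By [CBV], $n=\mathsf a_v(1)$.

**Proposition 9.** The map $\iota:\mathcal G(Y)\to\mathcal G(A)$ is an isomorphism, and both spaces have dimension $n$.

*Proof.* The map is onto by Lemma 8(b). In $\mathcal G(Y)$ we have $(1-z^d)\,a*f=\hbar\{a,f\}$, and $\{a,f\}$ has smaller degree than $a*f$. By the monomial basis and induction on degree, lifts of a basis of $\mathcal H_v$ span $\mathcal G(Y)$. By (8), $\dim\mathcal G(Y)\le n$.

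It remains to construct $n$ independent functionals on $\mathcal G(A)$. By homogeneity we may set $\hbar=1$. The construction is a formal residue version of the sphere integrals in [DFPY].

**Step 1: the functionals.** Fix a coset $c\in\frac12\Lambda/\Lambda$. Let $G_c$ be the Levi subgroup whose roots are integral on $c$. Let $W_c$ be its Weyl group and $\Delta_c$ the product of all its roots. Let $N_c\subset N_v$ be the sum of the weight spaces whose weights take values in $\frac12+\mathbb Z$ on $c$.

Put $\theta=\sum_\nu x_\nu$ and $r=\operatorname{rk}\Lambda$. No hyperplane spanned by weights contains $\theta$, since each such hyperplane annihilates some $1_S$ with $\infty\notin S\neq\emptyset$.

For $x_0\in c$, replace each weight of $N_c$ by the form $\ell=\pm\varphi$ with $\ell(x_0)>0$. The Jeffrey–Kirwan residue $JK_{x_0}$ is the linear functional on rational functions with poles along these forms that satisfies the following rules [BV]:

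- It vanishes in degrees other than $-r$.
- It vanishes on fractions whose denominator forms do not span.
- For a basis $\ell_1,\dots,\ell_r$, its value on $1/(\ell_1\cdots\ell_r)$ is $1$ if $\theta\in\operatorname{Cone}(\ell_i)$, and $0$ otherwise.

No determinant appears, because the weights form a unimodular system. By partial fractions, the value on a given function depends only on the signs of the forms in its denominator.

For $g\in\mathbb C[y]^{W_c}$ and $a\in A_0$, define
$$T_g(a)=\sum_{x_0\in c}z^{x_0}\,JK_{x_0}\!\left(\frac{a_0(x_0+y)\,g(y)\,\Delta_c(y)}{\prod_{\varphi\in N_c}\hat\varphi(y)}\right).$$
Here $a_0$ is the coefficient of $r^0$, and $z^{x_0}$ records the charge of $x_0$. We expand the numerator in $y$, and expand the factors $1/\hat\varphi$ in the masses.

A point $x_0$ contributes only if $\theta$ is a positive combination of a basis of forms that are positive on $x_0$. So only finitely many points contribute below any bound on $\theta(x_0)$. Thus $T_g$ takes values in a Novikov ring over $\mathbb C[[m_e]]$. This ring is a domain, and we pass to its fraction field.

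**Step 2: the trace identity.** Let $a\in A_d$ and $b\in A_{-d}$. Put $F_\lambda(x)=a_\lambda(x)b_{-\lambda}(x+\lambda)$. Then
$$(ab)_0=\sum_\lambda F_\lambda(x),\qquad(ba)_0=\sum_\lambda F_\lambda(x-\lambda).$$
The polynomial $\Delta_c$ vanishes doubly on each of its root hyperplanes. So by (C2), $F_\lambda(x_0+y)\Delta_c(y)$ is regular at $y=0$. The factors $e_{\pm\lambda}$ make it divisible by $\hat\varphi(y)$ whenever $\varphi(x_0)$ and $\varphi(x_0+\lambda)$ have opposite signs.

Hence $JK_{x_0}$ and $JK_{x_0+\lambda}$ agree on the corresponding fraction. Reindexing the sum gives $T_g(ba)=z^dT_g(ab)$.

**Step 3: the residues as intersection numbers.** To prove independence we may set the masses to zero. Let $\mathbb C^*$ act on $M$ by scaling $N_v\oplus N_v^*$. The fixed locus of $-1$ is the disjoint union, over $c$ modulo $W$, of the varieties
$$M_c=\bigl(\mu^{-1}(0)\cap(N_c\oplus N_c^*)\bigr)^{ss}/G_c.$$
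These are Nakajima varieties of the bipartite double cover of the quiver. Nakajima varieties have no odd cohomology, so comparing Euler characteristics gives $\sum_c\dim H^*(M_c)=n$. By Kirwan surjectivity [MN], $\mathbb C[y]^{W_c}\to H^*(M_c)$ is onto.

The $\mathbb C^*$-fixed locus of $M_c$ is a union of smooth projective varieties $M_\rho$, indexed by cocharacters $\rho\in2c$ modulo $W_c$. Points of $M_\rho$ are represented by vectors of $\rho$-weight $1$. Kirwan surjectivity and localization show that $\mathbb C[y]^{W_\rho}\to H^*(M_\rho)$ is onto.

The variety $M_c$ retracts onto its projective core. The core is the union of the affine bundles
$$\mathcal L_\rho=\{s\in M_c:\lim_{t\to\infty}ts\in M_\rho\}\longrightarrow M_\rho.$$

Let $V^+\subset N_c\oplus N_c^*$ be the sum of the positive $\rho$-weight spaces. Let $P\subset G_c$ be the parabolic of nonnegative weights, with nilradical $\mathfrak u$. On the smooth compact variety $X_\rho=(V^+)^{ss}/P$, the moment map is a section of $\mathfrak u$. Its zero locus $Z_\rho$ maps to the core and carries a localized Euler class $[Z_\rho]^{\rm vir}$.

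Consider the open part of $Z_\rho$ where the weight-one component is semistable. It is isomorphic to $\mathcal L_\rho$. The section is transverse there: at a semistable vector of weight one, $d\mu$ is surjective and graded, and the open part contracts onto such vectors.

The rest of $Z_\rho$ maps to pieces $\mathcal L_{\rho'}$ with $\theta(\rho')<\theta(\rho)$. Indeed, a semi-invariant of weight $j\theta$ and degree $e$ that is nonzero on $V^+$ satisfies $e\le j\theta(\rho)$. Equality means that its restriction involves only weight-one coordinates. It follows that for $s\in\mathcal L_{\rho'}$, the number $\theta(\rho')$ is the maximum of $e/j$ over semi-invariants not vanishing at $s$. This proves the assertion. It also shows that $\theta(\rho)$ filters the core by closed sets.

Consequently the classes $f\cap[Z_\rho]^{\rm vir}$, for $f\in\mathbb C[y]^{W_\rho}$, span $H_*(M_c)$. Their pairings with $g$ are
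$$\int_{[Z_\rho]^{\rm vir}}fg=\int_{X_\rho}fg\,e(\mathfrak u)=\pm\frac1{|W_\rho|}\,JK_{\rho/2}\!\left(\frac{f\,g\,\Delta_c}{\prod_{\varphi\in N_c}\varphi}\right). \tag{11}$$

The second equality is Martin's abelianization argument [Ma]. Let $\mathsf K\subset G_c$ be a maximal compact subgroup, with maximal torus $\mathsf T$ and real moment map $\mu_{\mathbb R}$. Since $G_c=\mathsf KP$, the manifold $(V^+\cap\mu_{\mathbb R}^{-1}(\theta))/\mathsf T$ is a $(\mathsf K\cap P)/\mathsf T$-bundle over $X_\rho$. It is also the transverse zero locus of a section of $\operatorname{Lie}\mathsf K/\operatorname{Lie}\mathsf T$ on the projective toric quotient of $V^+$. The Euler classes of this bundle, of the vertical tangent bundle and of $\mathfrak u$ multiply to $\pm\Delta_c$. Integration over the toric quotient is the stated residue.

**Step 4: independence.** Choose $g_1,\dots,g_n$ representing bases of the spaces $H^*(M_c)$. By Step 3, we can choose pairs $(\rho_j,f_j)$ for which the matrix of residues in (11) is invertible. Entries belonging to different classes $c$ are taken to be zero.

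By the Chinese remainder theorem, there is $F_j\in\mathbb C[x]^W$ whose expansion at $\rho_j/2$ agrees with $f_j$ to high order. We may also require that it vanish to high order at the finitely many other contributing $W$-orbits with $\theta\le\theta(\rho_j/2)$.

The constant term of the matrix $\bigl(z^{-\rho_j/2}T_{g_i}(F_j)\bigr)$ is then our invertible matrix, up to nonzero column factors. All its other terms have positive total degree in $z$. So its determinant is nonzero, and $\dim\mathcal G(A)\ge n$. ∎

## 7. Proof of the theorem

We show that (10) is injective. By Proposition 6, $\mathcal T$ is free, so it suffices to do this over $\mathbb F=\operatorname{Frac}(k)$. Let $\psi$ be any linear functional on $\mathcal T\otimes\mathbb F$. We must extend it to a trace on $A\otimes\mathbb F$.

Put $O=\mathbb F[[\zeta_i:i\ne\infty]]$ and $z_i=e^{\hbar\zeta_i}$. This embeds $\mathbb L$ in $\operatorname{Frac}O$. Write $\zeta\cdot x=\sum_\nu\zeta_{\operatorname{colour}(\nu)}x_\nu$, and define
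$$\psi_\zeta(f)=\psi(e^{\zeta\cdot x}f)\in O\qquad(f\in Y_v).$$
For unframed $a\in Y_d$ we have $\tau(e^{\zeta\cdot x}a)=z^{-d}e^{\zeta\cdot x}\tau(a)$. Therefore $\psi_\zeta(f\cdot a)=z^d\psi_\zeta(a*f)$, so $\psi_\zeta$ is a functional on $\mathcal G(Y)$.

By Proposition 9, $\psi_\zeta=T\circ\iota$ for a twisted trace $T:A_0\to\operatorname{Frac}O$. We have $T(R)=\psi_\zeta(R)\subset O$. Lemma 8(b) then gives $T(A_0)\subset O$.

We may therefore set $\zeta=0$. The resulting functional on $A_0$, extended by zero on the other charges, is a trace on $A\otimes\mathbb F$ that pulls back to $\psi$.

Hence $\mathcal T\cong\operatorname{Tr}(A)$, and the theorem follows from Propositions 1 and 6. ∎

For the corollary, specialize the free module $\operatorname{Tr}(A)$ at $\hbar=1$ or at $\hbar=0$. Then use that characters of distinct simple modules are linearly independent, and that $HP_0$ of a smooth affine symplectic variety is its top algebraic de Rham cohomology. ∎
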